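\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\K{\mathbb{K}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\br}{\mathbf r}
\def\reg{\operatorname{reg}}
\def\supp{\operatorname{supp}}
\def\ind{\operatorname{ind}}
\def\End{\operatorname{End}}
\def\diag{\operatorname{diag}}
\def\coker{\operatorname{Coker}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{conve}[equation]{Convention}
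\theoremstyle{remark}
\newtheorem{nota}[equation]{Notation}

\title{Homotopy types and stable isomorphisms of Leavitt path algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the Leavitt path algebras of all countable graphs, over any nonzero commutative ring, up to stable polynomial homotopy equivalence. The invariant is the complex $I-A^t$, taken up to chain homotopy equivalences which respect positivity and supports. It also determines the stable homotopy type of the graph $C^*$-algebra. We deduce that two unital Leavitt path algebras are homotopy equivalent if and only if the corresponding $C^*$-algebras are isomorphic. No simplicity is assumed. We also show that the algebraic Kirchberg--Phillips question has a positive answer, over every field, once a single isometry is freely adjoined to the algebras.
\end{abstract}

\maketitle

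\section{Introduction}\label{sec:intro}

Unital graph $C^*$-algebras are classified by their ordered filtered $K$-theory together with the class of the unit \cite{errs}. No such theorem is known for Leavitt path algebras, even for simple ones. The \emph{algebraic Kirchberg--Phillips question} \cite{aalp} asks whether a purely infinite simple Leavitt path algebra of a finite graph is determined by $(K_0,[1])$; see \cite{ch} for a survey. Corti\~nas and Montero approached it through the bivariant algebraic $K$-theory $kk$. They proved in \cite{cm1} that, over a field, the class in $kk$ of a unital Leavitt path algebra is determined by $K_0$ and the number of singular vertices. In \cite{cm2} they used this to answer the question up to polynomial homotopy. In this article we solve the homotopy classification problem for all countable graphs, and we answer the question up to isomorphism after a mild stabilization.

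Let $\ell$ be a nonzero commutative unital ring, and let $L(E)$ and $C^*(E)$ be the Leavitt path algebra over $\ell$ and the $C^*$-algebra of a graph $E$. \emph{Homotopy} is the equivalence relation on algebra homomorphisms $A\to B$ generated by identifying the values at $0$ and at $1$ of each homomorphism $A\to B[t]$. A \emph{homotopy equivalence} is a homomorphism which is invertible up to homotopy. Write $M_\infty A$ for the algebra of finitely supported $\N\times\N$ matrices over $A$, and $\K$ for the compact operators on $\ell^2(\N)$. For unital algebras our result is the following.

\begin{thm}\label{intro:unital}
Let $E$ and $F$ be countable graphs with finitely many vertices.
\begin{itemize}
\item[i)] $L(E)$ and $L(F)$ are homotopy equivalent if and only if $C^*(E)\cong C^*(F)$.
\item[ii)] $M_\infty L(E)$ and $M_\infty L(F)$ are homotopy equivalent if and only if $C^*(E)\otimes\K\cong C^*(F)\otimes\K$.
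\end{itemize}
\end{thm}

Thus the invariant of \cite{errs} classifies all unital Leavitt path algebras of countable graphs up to homotopy, and the classification does not depend on $\ell$. Abrams and Tomforde \cite{at} asked how isomorphism of Leavitt path algebras is related to isomorphism of graph $C^*$-algebras. Theorem \ref{intro:unital} identifies the algebraic relation which corresponds exactly to the latter.

The theorem is deduced from one in which the number of vertices is not restricted. Every countable graph has a row-finite \emph{model} $G$, obtained by desingularizing its infinite emitters. A \emph{positive equivalence} between two row-finite graphs is a chain homotopy equivalence between their complexes
\[
I-A_G^t:\Z^{(\reg(G))}\longrightarrow\Z^{(G^0)}
\]
which is given by nonnegative matrices in degree zero and is compatible with hereditary saturated sets; see Definition \ref{defi:positive}.

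\begin{thm}\label{intro:general}
The following are equivalent for countable graphs $E$ and $F$.
\begin{itemize}
\item[i)] The algebras $M_\infty L(E)$ and $M_\infty L(F)$ are homotopy equivalent.
\item[ii)] The $C^*$-algebras $C^*(E)\otimes\K$ and $C^*(F)\otimes\K$ are homotopy equivalent.
\item[iii)] The models of $E$ and $F$ are positively equivalent.
\end{itemize}
\end{thm}

The homotopy equivalences that we construct in i) are defined over $\Z$. The invariant in iii) is strictly finer than the class in $kk$ and the monoid of finitely generated projective modules taken together (Example \ref{ex:bias}).

We now turn to isomorphisms. Let $\cT=\ell\langle X,Y\mid YX=1\rangle$ be the Toeplitz algebra. It is the Cohn algebra of a single loop, so it is isomorphic to $\ell$ in $kk$ by \cite[Theorem 4.2]{cm1}. The unital coproduct $A*\cT$ is the result of freely adjoining one isometry to $A$.

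\begin{thm}\label{intro:kp}
Let $\ell$ be a field, and let $E$ and $F$ be finite graphs such that $L(E)$ and $L(F)$ are purely infinite simple. Then
\[
L(E)*\cT\cong L(F)*\cT\iff (K_0(L(E)),[1])\cong (K_0(L(F)),[1]).
\]
\end{thm}

In particular $L_2*\cT\cong L_{2^-}*\cT$, where $L_{2^-}$ is the Cuntz splice of the Leavitt algebra $L_2$. We do not decide whether the factor $\cT$ can be cancelled. So the original question, and in particular whether $L_2\cong L_{2^-}$, is not settled here.

The closest earlier results are as follows. For finite graphs with purely infinite simple algebras and $\ell$ a field, Theorem \ref{intro:unital} follows from \cite{cm2} and \cite{ror}; for such graphs, algebraic and $C^*$-algebraic homotopy were compared in \cite{lift}. For finite primitive graphs a graded homotopy classification is in \cite{arnone}. Classification up to Morita equivalence is known for purely infinite simple algebras of finite graphs with the same $\det(I-A^t)$ \cite{alps}, and for simple unital algebras of graphs with infinite emitters \cite{rt}. Graded Morita equivalence for finite essential graphs was recently identified with strong shift equivalence \cite{bd}. Algebraic and topological filtered $K$-theory are compared in \cite{ahl}. Complexes filtered by ideals appear as invariants in \cite{bh} and \cite{bm}.

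As in \cite{ror} and \cite{cm2}, two homomorphisms out of $L(G)$ which agree on vertices differ by invertible elements in certain corners, and one has to deform these elements. Outside the purely infinite simple case this is not controlled by $K_1$. We avoid the difficulty by using only invertible elements built from the Cuntz--Krieger relations. For these, the abelian property of chip-firing games \cite{bls} gives what is needed, for every graph.

Here is the plan of the article. Section \ref{sec:positive} introduces positive equivalence and models. Section \ref{sec:words} contains the two combinatorial results on which the article rests, Propositions \ref{prop:exist} and \ref{prop:tr}. In Section \ref{sec:lift} we lift positive equivalences to homotopy equivalences (Theorem \ref{thm:lift}). In Section \ref{sec:index} we go in the other direction, using the computation of the $K$-theory of Cohn algebras in \cite{cm1} (Theorem \ref{thm:functor}). Theorems \ref{intro:general} and \ref{intro:unital} are proved in Section \ref{sec:class}, and Theorem \ref{intro:kp} in Section \ref{sec:iso}.

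\begin{nota}\label{nota}
We put $\N=\{0,1,2,\dots\}$, and write $\N^{(S)}$ and $\Z^{(S)}$ for the free abelian monoid and group on a set $S$. All graphs $E=(E^0,E^1,r,s)$ are countable. A vertex is \emph{regular} if it emits at least one and only finitely many edges, and $\reg(E)$ is the set of regular vertices. A graph is \emph{row-finite} if no vertex emits infinitely many edges. The \emph{Cohn algebra} $C(E)$ is generated by orthogonal idempotents $v\in E^0$ and elements $e=s(e)er(e)$ and $e^*=r(e)e^*s(e)$ $(e\in E^1)$ subject to $e^*f=\delta_{e,f}r(e)$. The algebra $L(E)$ is its quotient by the elements
\[
q_v=v-\sum_{s(e)=v}ee^*\qquad(v\in\reg(E)).
\]
We refer to \cite{book} for the basic properties of these algebras.
\end{nota}

\section{Positive equivalence of graphs}\label{sec:positive}

From now on $G$ and $G'$ denote row-finite graphs. For $v\in\reg(G)$ put
\[
\br(v)=\sum_{s(e)=v}r(e)\in\N^{(G^0)},\qquad \partial v=v-\br(v).
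\]
The homomorphism $\partial:\Z^{(\reg(G))}\to\Z^{(G^0)}$ is the map $I-A_G^t$. A set $H\subset G^0$ is \emph{hereditary} if $s(e)\in H$ implies $r(e)\in H$, and \emph{saturated} if it contains every regular $v$ with $\supp\br(v)\subset H$. For $x\in\N^{(G^0)}$ let $H(x)$ be the smallest hereditary saturated set containing $\supp x$.

\begin{defi}\label{defi:arrow}
Let $x,y\in\N^{(G^0)}$. An \emph{arrow} $z:x\to y$ is an element $z\in\Z^{(\reg(G))}$ such that
\[
\partial z=x-y\quad\text{and}\quad \supp z\subset H(x)=H(y).
\]
\end{defi}

For example, a regular vertex $v$ is an arrow $v\to\br(v)$. If $z:x\to y$ and $z':x'\to y'$ are arrows, then so are $-z:y\to x$ and $z+z':x+x'\to y+y'$, and also $z+z':x\to y'$ when $y=x'$.

\begin{defi}\label{defi:positive}
A \emph{positive map} $G\to G'$ is a pair of additive maps
\[
R:\N^{(G^0)}\to\N^{(G'^0)},\qquad U:\Z^{(\reg(G))}\to\Z^{(\reg(G'))}
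\]
such that $Uv$ is an arrow $Rv\to R\br(v)$ for every $v\in\reg(G)$. A \emph{homotopy} from $(R,U)$ to $(R',U')$ is a homomorphism $T:\Z^{(G^0)}\to\Z^{(\reg(G'))}$ such that $Tv$ is an arrow $Rv\to R'v$ for every $v\in G^0$, and
\[
U-U'=T\partial.
\]
A \emph{positive equivalence} is a positive map which has an inverse up to homotopy.
\end{defi}

The next lemma shows that positive maps can be composed, and that composition respects homotopy.

\begin{lem}\label{lem:functor}
If $(R,U)$ is a positive map and $z:x\to y$ is an arrow, then $Uz$ is an arrow $Rx\to Ry$.
\end{lem}
\begin{proof}
We have $\partial U=R\partial$. Because $H(Rv)=H(R\br(v))$ for regular $v$, the set of those $v$ with $\supp Rv\subset H(Rx)$ is hereditary and saturated. So it contains $H(x)$. Hence $H(Rx)$ contains $\supp Ry$, and it contains $\supp Uv$ for all $v\in\supp z$. By symmetry $H(Rx)=H(Ry)$.
\end{proof}

\begin{conve}\label{conve}
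Most of our arguments apply in two settings. The \emph{algebraic setting} is the one in which we write them. In the \emph{analytic setting} one reads $C^*(G)$ for $L(G)$, the Toeplitz $C^*$-algebra of $G$ for $C(G)$, $B\otimes\K$ for $M_\infty B$, and $C([0,1],B)$ for $B[t]$. Homomorphisms and functors then preserve the involution, idempotents are projections, isomorphisms between them are unitary, and ideals and subalgebras are closed. We indicate the places where the two settings differ.
\end{conve}

Let $\xi=(\xi_i)_{i\in I}$ be a countable family of vertices of $G$, repetitions being allowed. Write $L(G)_\xi\subset M_\infty L(G)$ for the algebra of those $I\times I$ matrices whose $(i,j)$ entry is in $\xi_iL(G)\xi_j$. The family listing each vertex once gives back $L(G)$. We call $\xi$ \emph{full} if no proper hereditary saturated set contains all its members.

Let $E$ be any graph. For each vertex $v=v_0$ which emits infinitely many edges $e_1,e_2,\dots$, add vertices $v_1,v_2,\dots$ and replace these edges by edges $f_n:v_{n-1}\to v_n$ and $g_n:v_{n-1}\to r(e_n)$ $(n\geq1)$. We call the resulting row-finite graph $G$ a \emph{model} of $E$. The construction is that of \cite{dt} and \cite{aap}. The family $\xi=E^0$ is full in $G$, and in both settings
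\begin{equation}\label{model}
L(E)\cong L(G)_\xi,\qquad e_n\mapsto f_1\cdots f_{n-1}g_n.
\end{equation}
Indeed, the image of $p_n=v-\sum_{i\le n}e_ie_i^*$ is $f_1\cdots f_nf_n^*\cdots f_1^*$, so \eqref{model} is onto. The substitution $v_n,f_n,f_n^*\mapsto p_n$, $g_n\mapsto e_n$, $g_n^*\mapsto e_n^*$ induces a left inverse.

\section{Monomial isomorphisms}\label{sec:words}

A \emph{tuple} is a finite, possibly empty, sequence of vertices. We use the same letter for a tuple and for the sum of its entries in $\N^{(G^0)}$. Let $\cP(G)$ be the additive category whose objects are the tuples, and in which a morphism $(v_j)\to(w_i)$ is a matrix with $(i,j)$ entry in $w_iL(G)v_j$. Direct sum is concatenation. Order the edges leaving each regular vertex $v$, so that $\br(v)$ becomes a tuple. The defining relations of $L(G)$ say precisely that the column
\[
c_v=(e^*)_{s(e)=v}:v\longrightarrow\br(v)
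\]
is an isomorphism, whose inverse is the row $(e)_{s(e)=v}$.

By a \emph{functor} $f:\cP(G)\to\cP(G')$ we mean a linear functor which preserves concatenation. To give one is to choose arbitrary tuples $f(v)$ $(v\in G^0)$ and arbitrary isomorphisms $f(c_v):f(v)\to f(\br(v))$ $(v\in\reg(G))$. In the analytic setting this is the universal property of $C^*(G)$. For each family $\xi$, the functor $f$ induces a homomorphism
\[
f_\xi:L(G)_\xi\longrightarrow L(G')_{f(\xi)},
\]
where $f(\xi)$ is the concatenation of the tuples $f(\xi_i)$.

A \emph{move} is an isomorphism of one of the following three kinds.
\begin{itemize}
\item A \emph{reordering} of a tuple, given by a permutation matrix. Its \emph{index} is $0$.
\item A \emph{firing} $1\oplus c_v\oplus1$ of a regular vertex $v$. Its index is $v$.
\item The inverse of a firing of $v$. Its index is $-v$.
\end{itemize}
A \emph{word} is a composable sequence of moves. Its \emph{value} is their composite and its \emph{index} is the sum of their indices. An isomorphism is \emph{monomial} if it is the value of a word.

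\begin{prop}\label{prop:exist}
Let $x$ and $y$ be tuples. The indices of the words from $x$ to $y$ are exactly the arrows $x\to y$.
\end{prop}
\begin{proof}
The index of a move is an arrow, hence so is that of a word. Conversely let $z:x\to y$ be an arrow. Think of $x$ and $y$ as distributions of chips on the vertices. Firing $v$ in $x$ replaces $(x,z)$ by $(x-\partial v,z-v)$, and firing it in $y$ replaces $(y,z)$ by $(y-\partial v,z+v)$. It suffices to reach $z=0$ by such steps, since then $x$ and $y$ differ by a reordering. A chip can be moved along any path by firing the sources of its edges in turn; this may create further chips.

Write $v\geq w$ if there is a path, possibly of length zero, from $v$ to $w$. A \emph{component} is a class for the associated equivalence relation. We use induction on the number of components which meet $\supp z$. Let $C$ be maximal among them. We will arrange that $z$ vanishes on $C$, without changing it elsewhere. By maximality, the equation $\partial z=x-y$ gives
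\begin{align}
x_u&=y_u &&(u\geq C,\ u\notin C),\label{above}\\
x_u-y_u&=z_u-\sum_{s(e)\in C,\ r(e)=u}z_{s(e)} &&(u\in C).\label{inside}
\end{align}
If $C$ contains no closed path of positive length, then $C=\{v\}$ and $x_v-y_v=z_v$. So we can fire $v$ exactly $|z_v|$ times, in $x$ or in $y$ according to the sign of $z_v$.

Suppose that $C$ contains such a path. Then the vertices $u\not\geq C$ form a hereditary saturated set. Since $C$ meets $H(x)=H(y)$, each of $x$ and $y$ has a chip at some vertex $\geq C$. If one of these two chips is outside $C$, then by \eqref{above} both $x$ and $y$ have a chip at that vertex. We move these into $C$ along the same path, which does not change $z$. Thus we may assume that both $x$ and $y$ have a chip in $C$. From here on only vertices of $C$ are fired. There are two cases.

Suppose first that every vertex of $C$ emits exactly one edge with range in $C$, so that $C$ is a cycle. Summing \eqref{inside} shows that $x$ and $y$ have equally many chips in $C$. Move all of them to one vertex. Now $x=y$ on $C$, so by \eqref{inside} $z$ has a constant value $m$ on $C$. Send one chip $|m|$ times round the cycle, in $x$ if $m>0$ and in $y$ if $m<0$.

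Suppose next that some vertex of $C$ emits two edges with range in $C$. Move a chip of $x$ and a chip of $y$ to the same vertex of $C$, and call the resulting arrow $z$ again. Starting from one chip in $C$ we can produce any number of chips in $C$, and move them to any prescribed vertices of $C$. Doing this in the same way in $x$ and in $y$ leaves $z$ unchanged, and achieves $x_v,y_v\geq|z_v|$ for all $v\in C$. Finally fire each $v\in C$ exactly $|z_v|$ times, in $x$ or in $y$ according to the sign of $z_v$.
\end{proof}

A \emph{transposition} of a tuple $x$ is an automorphism $\omega^{-1}\sigma\omega$, where $\omega:x\to y$ is monomial and $\sigma$ is the reordering of $y$ which exchanges two equal entries. The following is a form of Matui's property TR. It was proved in \cite{matui} for irreducible shifts of finite type and in \cite{no} for a class of strongly connected graphs with infinite emitters.

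\begin{prop}\label{prop:tr}
The value of a word of index $0$ from a tuple $x$ to itself is a product of transpositions.
\end{prop}
\begin{proof}
The groups generated by transpositions are preserved under conjugation by monomial isomorphisms. So we may divide the groupoid of monomial isomorphisms by them. In the quotient, any two reorderings between the same two tuples coincide, and we use them to identify tuples with the same image in $\N^{(G^0)}$. Any two firings of $v$ from a given object then coincide too; call this morphism $\phi_v$. If an object has chips at two distinct regular vertices $v$ and $w$, then
\begin{equation}\label{commute}
\phi_v\phi_w=\phi_w\phi_v
\end{equation}
on it, since the two firings affect different summands.

Suppose that in our word the inverse of a firing of $v$ is immediately followed by a firing of $w$. If $v=w$ they cancel. If $v\ne w$, we may replace $\phi_w\phi_v^{-1}$ by $\phi_v^{-1}\phi_w$, by \eqref{commute}. Neither step changes the index. After finitely many steps the word has the form $\beta^{-1}\alpha$, where $\alpha$ and $\beta$ are sequences of firings which start at $x$. Because the index is $0$, each vertex is fired equally often in $\alpha$ and in $\beta$.

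We show that $\alpha=\beta$ in the quotient by induction on their common length. Let $v$ be the first vertex fired in $\alpha$. Then $x$ has a chip at $v$, and this chip stays in place until the first firing of $v$ in $\beta$. By \eqref{commute} we can bring that firing to the beginning of $\beta$. Now cancel it and apply the inductive hypothesis.
\end{proof}

\begin{lem}\label{lem:full}
Let $\xi$ be a full family. Then every vertex is a retract in $\cP(G)$ of a tuple of members of $\xi$, and $M_\infty L(G)_\xi\cong M_\infty L(G)$.
\end{lem}
\begin{proof}
Consider those vertices $w$ for which there is a monomial isomorphism $x_w\to w\oplus y_w$, with $x_w$ a tuple of members of $\xi$ and $y_w$ any tuple. They form a hereditary saturated set which contains the members of $\xi$, so all vertices have this property.

Let $\xi^\infty$ consist of countably infinitely many copies of $\xi$, so that $M_\infty L(G)_\xi=L(G)_{\xi^\infty}$. Choose pairwise disjoint subtuples of $\xi^\infty$, among them infinitely many copies of each $x_w$. Conjugation by the corresponding block diagonal matrix identifies $L(G)_{\xi^\infty}$ with $L(G)_\eta$, for a countable family $\eta$ in which every vertex occurs infinitely often. The latter algebra is $M_\infty L(G)$.
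\end{proof}

\section{Lifting positive equivalences}\label{sec:lift}

\begin{lem}\label{lem:deform}
For each $v\in\reg(G)$ let $u_v\in vL(G)v$ be a product of transpositions. Let $h$ be the endomorphism of $L(G)$ which fixes the vertices and sends $c_v$ to $c_vu_v$. Then there is a homomorphism $L(G)\to L(G)[t]$ fixing the vertices, whose value at $1$ is $h$ and whose value at $0$ is an automorphism.
\end{lem}
\begin{proof}
Put
\[
\sigma(t)=\begin{bmatrix}1-t^2&t^3-2t\\ t&1-t^2\end{bmatrix}\begin{bmatrix}1&0\\0&-1\end{bmatrix}.
\]
The first factor is the matrix of determinant $1$ used in \cite[Lemma 2.1]{cm1}. In the analytic setting replace it by the rotation of angle $\pi t/2$. Then $\sigma(1)$ exchanges the two coordinates and $\sigma(0)=\diag(1,-1)$. Substitute $\sigma(t)$ for the exchange $\sigma$ in each transposition $\omega^{-1}\sigma\omega$ occurring in $u_v$. This gives an invertible element $u_v(t)\in vL(G)v[t]$ with $u_v(1)=u_v$. The assignment $c_v\mapsto c_vu_v(t)$ defines a homomorphism $L(G)\to L(G)[t]$. It remains to see that its value $\delta$ at $0$ is an automorphism.

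Let $D\subset L(G)$ be the commutative subalgebra spanned by the elements $\alpha\alpha^*$, with $\alpha$ a path. Conjugation by a move sends diagonal matrices over $D$ to diagonal matrices over $D$. Hence $d_v=u_v(0)$ is a product of elements of $vD$ of square $v$, so $d_v\in D$ and $d_v^2=v$. We have $\delta(e)=d_{s(e)}e$ and $\delta(e^*)=e^*d_{s(e)}$. If $\delta$ fixes $\alpha\alpha^*$, then
\[
\delta(e\alpha\alpha^*e^*)=d_{s(e)}e\alpha\alpha^*e^*d_{s(e)}=e\alpha\alpha^*e^*.
\]
So $\delta$ fixes $D$ pointwise, and therefore $\delta^2$ is the identity.
\end{proof}

Let $(R,U):G\to G'$ be a positive map. A \emph{lift} of $(R,U)$ is a functor $f:\cP(G)\to\cP(G')$ such that the tuple $f(v)$ has sum $Rv$, and $f(c_v)$ is the value of a word of index $Uv$. Lifts exist by Proposition \ref{prop:exist}. A lift sends the value of a word of index $z$ to the value of a word of index $Uz$.

\begin{thm}\label{thm:lift}
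Let $f$ be a lift of a positive equivalence $(R,U):G\to G'$. Then, in both settings, $f_\xi:L(G)_\xi\to L(G')_{f(\xi)}$ is a homotopy equivalence for every family $\xi$.
\end{thm}
\begin{proof}
Let $g$ be a lift of a homotopy inverse $(S,V)$, and let $T$ be a homotopy from $(SR,VU)$ to the identity. By Proposition \ref{prop:exist}, for each vertex $v$ there is an isomorphism $\theta_v:gf(v)\to v$ which is the value of a word of index $Tv$. Extend $\theta$ to tuples by direct sums, and let $h$ be the conjugate of $gf$ by $\theta$. The functor $h$ is the identity on objects, and
\[
u_v=c_v^{-1}h(c_v)=c_v^{-1}\,\theta_{\br(v)}\,gf(c_v)\,\theta_v^{-1}
\]
is the value of a word of index
\[
-v+T\br(v)+VUv-Tv=(VU-1-T\partial)v=0.
\]
By Proposition \ref{prop:tr}, $u_v$ is a product of transpositions. The homotopy of Lemma \ref{lem:deform} fixes the vertices, so it can be applied entrywise to $L(G)_\xi$. It shows that $h_\xi$ is homotopic to an automorphism. Therefore $g_{f(\xi)}f_\xi$ is homotopic to an isomorphism. By symmetry, so is $f_{gf(\xi)}g_{f(\xi)}$. Thus $g_{f(\xi)}$ has both a left and a right inverse up to homotopy. So it is a homotopy equivalence, and so is $f_\xi$.
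\end{proof}

\section{The index and homotopy invariance}\label{sec:index}

In this section we work either in the algebraic setting with $\ell$ a field, or in the analytic setting. We write $K_*$ for homotopy algebraic $K$-theory in the first case and for topological $K$-theory in the second. Consider the extension
\begin{equation}\label{cohn}
0\to J\to C(G)\to L(G)\to0.
\end{equation}
We use the following known facts.
\begin{itemize}
\item[(a)] The ideal $J$ is a direct sum, indexed by $v\in\reg(G)$, of algebras of finitely supported matrices (respectively of compact operators), and $q_v$ has rank one in the $v$-th summand. The inclusion into $C(G)$ of the subalgebra spanned by the vertices induces an isomorphism in $K_*$. See \cite[Theorem 4.2 and (4.13)]{cm1} and \cite[\S8]{katsura}.
\item[(b)] Every idempotent matrix over $L(G)$ is isomorphic to a tuple \cite[Theorems 3.5 and 7.1]{amp}.
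\item[(c)] If $H$ is hereditary and saturated, then the ideal $I(H)$ it generates contains no vertex outside $H$. The subalgebra spanned by the spaces $vL(G)w$ with $v,w\in H$ is $L(G_H)$, where $G_H$ consists of $H$ and the edges that $H$ emits. See \cite[Chapter 2]{book} and \cite{bhrs}.
\item[(d)] In the algebraic setting $L(G)$ is $K$-regular; in particular $L(G)\to L(G)[t]$ induces an isomorphism of Grothendieck groups. See \cite{abc} and \cite[Example 5.5]{cm1}.
\end{itemize}
By (a), the map $K_0(J)\to K_0(C(G))$ is identified with $\partial$.

Every tuple defines a diagonal idempotent matrix over $C(G)$. Hence an isomorphism $a:x\to y$ in $\cP(G)$ defines an element $[x,y,a]$ of the relative Grothendieck group of $C(G)\to L(G)$. By excision this group is $K_0(J)$. We call the resulting element the \emph{index}
\[
\ind(a)\in\Z^{(\reg(G))}.
\]
It is additive for composition and for direct sums, and it vanishes if $a$ lifts to an isomorphism over $C(G)$. If $x=y$, then up to a sign convention it is the image of $[a]\in K_1(L(G))$ under the boundary map of \eqref{cohn}.

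\begin{lem}\label{lem:index}
Let $a:x\to y$ be an isomorphism in $\cP(G)$.
\begin{itemize}
\item[i)] $\ind(a)$ is an arrow $x\to y$. If $a$ is the value of a word, then $\ind(a)$ is the index of that word.
\item[ii)] If $a(t):x\to y$ is an isomorphism over $L(G)[t]$, then $\ind a(0)=\ind a(1)$.
\item[iii)] Let $f:\cP(G)\to\cP(G')$ be a functor, and put $Rv=f(v)$ and $Uv=\ind f(c_v)$. Then $(R,U)$ is a positive map and $\ind f(a)=U\ind(a)$.
\end{itemize}
\end{lem}
\begin{proof}
i) The image of $[x,y,a]$ in $K_0(C(G))$ is $x-y$, so $\partial\ind(a)=x-y$. Isomorphic tuples vanish modulo the same ideals, so $H(x)=H(y)$ by (c); call this set $H$. Both $a$ and its inverse are matrices over $L(G_H)$, and the extension \eqref{cohn} for $G_H$ maps to that for $G$. Hence $\supp\ind(a)\subset H$. Reorderings lift to $C(G)$ and so have index $0$. Over $C(G)$ the column $c_v$ is an isomorphism from $v-q_v$ to $\br(v)$, so $\ind(c_v)=[q_v]=v$.

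ii) The automorphism $a(0)^{-1}a(1)$ has trivial class in $K_1(L(G))$, by homotopy invariance.

iii) The first assertion follows from i). The second holds for moves, and hence for monomial isomorphisms. By Proposition \ref{prop:exist} there is a monomial isomorphism $x\to y$ with the same index as $a$. So we may assume that $x=y$ and $\ind(a)=0$. Then $[a]\in K_1(L(G))$ comes from $K_1(C(G))$. By (a), this group is zero in the analytic setting, and is generated by the scalar automorphisms $\lambda v$ $(\lambda\in\ell^\times)$ in the algebraic setting. The homomorphism $L(G)\to M_\infty L(G')$ defined by $f$ takes scalar automorphisms to scalar automorphisms, and these lift to $C(G')$. Therefore $\ind f(a)=0$.
\end{proof}

Let $A=L(G)_\xi$ and $B=L(G')_{\xi'}$, where $\xi$ and $\xi'$ are full. By (b) and Lemma \ref{lem:full}, the category $\cI(A)$ of idempotent matrices over $A$ is equivalent to $\cP(G)$. If $\xi$ is finite, the unit of $A$ corresponds to the tuple $\xi$. A homomorphism $\phi:A\to B$ induces a functor $\cI(A)\to\cI(B)$. So it induces a functor $f:\cP(G)\to\cP(G')$, unique up to natural isomorphism, and by Lemma \ref{lem:index} a positive map $(R,U)$.

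\begin{thm}\label{thm:functor}
The homotopy class of $(R,U)$ depends only on the homotopy class of $\phi$. This assignment preserves identities and composition. In particular, homotopy equivalences induce positive equivalences.
\end{thm}
\begin{proof}
Let $\theta:f\to f'$ be a natural isomorphism. Taking indices in $f'(c_v)\theta_v=\theta_{\br(v)}f(c_v)$ shows that $Tv=\ind(\theta_v)$ is a homotopy between the associated positive maps. So the choice of $f$ does not matter. Identities are clearly preserved, and composition is preserved by Lemma \ref{lem:index} iii).

Now let $\Phi:A\to B[t]$ be a homomorphism, and let $f$ and $f'$ be the functors attached to its values at $0$ and $1$, with positive maps $(R,U)$ and $(R',U')$. The homomorphism $\Phi$ gives an additive functor $P$ from $\cP(G)$ to idempotent matrices over $L(G')[t]$. We identify its values at $0$ and $1$ with $f$ and $f'$ by means of fixed natural isomorphisms.

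Fix $v\in G^0$, and put $p=P(v)$ and $H=H(f(v))$. An idempotent polynomial which vanishes at $0$ or at $1$ is zero, and the same is true of a continuous path of projections. Applying this modulo $I(H)$ shows that $p$ has entries in $I(H)[t]$. So $\supp f'(v)\subset H$, and by symmetry $H(f'(v))=H$.

We claim that there are a tuple $y_v$ of vertices of $H$ and an isomorphism
\[
w_v(t):f(v)\oplus y_v\longrightarrow P(v)\oplus y_v
\]
with $w_v(0)=1$. In the analytic setting this is standard, with $y_v$ empty. In the algebraic setting $p$ factors as $p=ab$ through a tuple of vertices of $H$. So $p$ is isomorphic to $bpa$, which is an idempotent matrix over $L(G'_H)[t]$. By (d), applied to $G'_H$, it is stably isomorphic to its value at $0$. Every idempotent matrix over $L(G'_H)[t]$ is a summand of a constant tuple, so we obtain $y_v$ and an isomorphism $w_v(t)$. Replacing it by $w_v(t)w_v(0)^{-1}$ proves the claim.

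The value $w_v(1)$ is an isomorphism $f(v)\oplus y_v\to f'(v)\oplus y_v$, and all vertices involved are in $H$. By Lemma \ref{lem:index} i), $Tv=\ind w_v(1)$ is an arrow $Rv\to R'v$. Define $y_x$ and $w_x$ for tuples $x$ by direct sums. For regular $v$, consider
\[
m(t)=\bigl(w_{\br(v)}(t)^{-1}\oplus1_{y_v}\bigr)\bigl(P(c_v)\oplus1_{y_v\oplus y_{\br(v)}}\bigr)\bigl(w_v(t)\oplus1_{y_{\br(v)}}\bigr),
\]
where the evident reorderings of summands are omitted. This is an isomorphism between constant tuples. The index of $m(0)$ is $Uv$, and that of $m(1)$ is $-T\br(v)+U'v+Tv$. By Lemma \ref{lem:index} ii) they agree. Thus $U-U'=T\partial$, and $T$ is a homotopy.
\end{proof}

\section{Classification up to homotopy}\label{sec:class}

We return to an arbitrary nonzero commutative ring $\ell$. Part 1) of the next theorem is Theorem \ref{intro:general}.

\begin{thm}\label{thm:class}
Let $E$ and $F$ be countable graphs with models $G$ and $G'$, and let $\xi=E^0$ and $\xi'=F^0$. The following hold in each of the two settings of Convention \ref{conve}.
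\begin{itemize}
\item[1)] $M_\infty L(E)$ and $M_\infty L(F)$ are homotopy equivalent if and only if there is a positive equivalence $G\to G'$.
\item[2)] Assume that $E^0$ and $F^0$ are finite. Then $L(E)$ and $L(F)$ are homotopy equivalent if and only if there are a positive equivalence $(R,U):G\to G'$ and an arrow $R\xi\to\xi'$.
\end{itemize}
\end{thm}
\begin{proof}
Let $(R,U)$ be a positive equivalence, with homotopy inverse $(S,V)$, and let $f$ be a lift. The family $f(G^0)$ is full, because $H(w)=H(RSw)$ for every $w\in G'^0$. By Theorem \ref{thm:lift}, $L(G)$ is homotopy equivalent to $L(G')_{f(G^0)}$. Apply $M_\infty$. By \eqref{model} and Lemma \ref{lem:full}, we obtain a homotopy equivalence $M_\infty L(E)\to M_\infty L(F)$.

If there is also an arrow $R\xi\to\xi'$ as in 2), then the tuples $f(\xi)$ and $\xi'$ are isomorphic, by Proposition \ref{prop:exist}. Hence $L(G')_{f(\xi)}\cong L(F)$, and $f_\xi$ gives a homotopy equivalence $L(E)\to L(F)$.

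For the converse implications in the algebraic setting, tensor with a residue field of $\ell$; so we may assume that $\ell$ is a field. By \eqref{model}, all algebras in the statement are of the form considered in Theorem \ref{thm:functor}. That theorem gives the required positive equivalence.

It remains to produce the arrow in 2), and for this it suffices to show that a homotopy equivalence $\phi:A\to B$ of unital algebras is unital. Let $\psi$ be a homotopy inverse. If $\Phi:B\to B[t]$ is unital at one endpoint, then the idempotent $1-\Phi(1)$ is zero. Hence $\phi\psi$ is unital. Multiplying $\phi\psi(1)=1$ by $\phi(1)$ gives $\phi(1)=1$.
\end{proof}

To pass from homotopy equivalence to isomorphism of $C^*$-algebras we use the theorem of Eilers, Restorff, Ruiz and S\o rensen \cite[\S3]{errs}. Their invariant is the ordered reduced filtered $K$-theory. It consists of the prime spectrum of the lattice of gauge invariant ideals, of the ordered $K_0$-groups and the $K_1$-groups of certain subquotients of these ideals, and of maps between them taken from six-term exact sequences. They prove that two $C^*$-algebras of countable graphs with finitely many vertices are stably isomorphic if their invariants are isomorphic, and that they are isomorphic if moreover the class of the unit is preserved.

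\begin{proof}[Proof of Theorem \ref{intro:unital}]
The conditions on the graphs in Theorem \ref{thm:class} are the same in both settings. So $L(E)$ and $L(F)$ are (stably) homotopy equivalent if and only if $C^*(E)$ and $C^*(F)$ are. It remains to check that a homotopy equivalence $\phi:A\to B$ between two graph $C^*$-algebras, or between their stabilizations, induces an isomorphism of the invariant of \cite{errs}.

Gauge invariant ideals are generated by projections \cite{bhrs}. Conversely an ideal generated by projections is gauge invariant, since homotopic projections are equivalent. For such an ideal $I\subset A$ let $\phi_*I$ be the ideal generated by $\phi(I)$. For the same reason, $\phi_*I$ depends only on the homotopy class of $\phi$. This construction is functorial, so $\phi_*$ is an isomorphism of the lattices of gauge invariant ideals. Moreover the homotopies which exhibit $\phi$ as an equivalence preserve each such ideal. Hence $\phi$ induces homotopy equivalences between all corresponding subquotients. The induced isomorphisms of $K$-groups respect order and six-term sequences. In the unital case $\phi$ is unital, as we saw above.
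\end{proof}

For simple algebras the invariant reduces to two abelian groups. The following extends the stable form of the classification in \cite{cm2} to all countable graphs and all ground rings.

\begin{coro}\label{coro:spi}
Let $E$ and $F$ be countable graphs whose $C^*$-algebras are purely infinite simple. Then $M_\infty L(E)$ and $M_\infty L(F)$ are homotopy equivalent if and only if $I-A_E^t$ and $I-A_F^t$ have isomorphic kernels and isomorphic cokernels.
\end{coro}
\begin{proof}
These groups are the $K$-groups of the $C^*$-algebras \cite{dtk}. They are homotopy invariant, and by the Kirchberg--Phillips theorem \cite{phillips} they determine the stable isomorphism class. Now apply Theorem \ref{intro:general}.
\end{proof}

\begin{ex}\label{ex:bias}
Let $\ell$ be a field. For $n=1,2$ let $E_n$ be the graph with vertices $u_1,u_2,w$ and
\[
\br(w)=6w,\qquad \br(u_1)=u_1+w,\qquad \br(u_2)=u_2+nw.
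\]
By \cite{amp}, the monoid of finitely generated projective $L(E_n)$-modules is presented by the relations $v=\br(v)$. It does not depend on $n$, because $u_2=u_2+2w$ implies $u_2=u_2+6w=u_2+w$. The two algebras are also isomorphic in $kk$, by \cite[Corollary 6.11]{cm1}.

However they are not stably homotopy equivalent. The smallest nonzero gauge invariant ideal of $C^*(E_n)$ is $I(\{w\})$, with $K_0$-group $\Z/5$. It is covered by the two ideals $I(\{u_i,w\})$, and both quotients have $K_1$-group $\Z$. The two boundary maps send generators to $\pm1$ and $\pm n$ in $\Z/5$. These agree up to sign for $n=1$ and not for $n=2$. Now apply Theorem \ref{intro:unital}.
\end{ex}

\section{Adjoining an isometry}\label{sec:iso}

In this section $\ell$ is a field. A \emph{presentation} consists of a finite set of generators and finitely many \emph{relations} $\rho_i:x_i\cong y_i$ between tuples of generators. It defines an $\ell$-linear additive category. The objects are the tuples, and the morphisms are freely generated by isomorphisms $\rho_i:x_i\to y_i$. This is a universal construction of Bergman \cite{berg2}. For a finite graph $G$, the relations $v\cong\br(v)$ $(v\in\reg(G))$ present $\cP(G)$.

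\begin{lem}\label{lem:tietze}
Let $\rho:x\cong y$ be a relation of a presentation, and suppose that the other relations yield an isomorphism $\omega:y\to y'$. Replace $\rho$ by a relation $\rho':x\cong y'$. Then the two presentations define categories which are isomorphic by a functor that is the identity on objects.
\end{lem}
\begin{proof}
Fix the other generating isomorphisms, and send $\rho'\mapsto\omega\rho$ and $\rho\mapsto\omega^{-1}\rho'$.
\end{proof}

\begin{lem}\label{lem:coprod}
Let $G$ be a finite graph and $u$ a vertex with $H(u)=G^0$. Let $\cQ$ be obtained from $\cP(G)$ by adding a generator $Z$ and a relation $u\cong u+Z$. Then $\End_\cQ(u)\cong uL(G)u*\cT$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:full}, every object of $\cP(G)$, and hence of $\cQ$, is a retract of a sum of copies of $u$. Let $B$ be a unital algebra. It follows that unital homomorphisms $\End_\cQ(u)\to B$ correspond to isomorphism classes of pairs consisting of a linear functor $P$ from $\cQ$ to finitely generated projective $B$-modules and an isomorphism $P(u)\cong B$. Such a pair has no nontrivial automorphisms. The same statements hold for $\cP(G)$ and $uL(G)u$. To extend a pair from $\cP(G)$ to $\cQ$ is to choose a module $P(Z)$ and an isomorphism $B\cong B\oplus P(Z)$. Up to isomorphism of $P(Z)$, this is the same as choosing $X,Y\in B$ with $YX=1$. So $\End_\cQ(u)$ has the universal property of the coproduct.
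\end{proof}

Let $\Gamma=\bigoplus_{i=1}^n\Z/d_i$ be a finite abelian group, where $n\ge 1$ and $d_i\geq1$. Let $\gamma\in\Gamma$ be the class of $(g_1,\dots,g_n)\in\N^n$. We define two graphs $G_+$ and $G_-$, both with vertices $u,v_1,\dots,v_n,w$. Let $\pi$ be the sum of all the vertices, put $g=\sum_ig_iv_i$, and choose $N>\max_ig_i$. In both graphs let
\begin{equation}\label{common}
\br(w)=w+\pi,\qquad \br(v_i)=(1+d_i)v_i+\pi.
\end{equation}
In $G_\pm$ let $\br(u)=a_\pm$, where
\[
a_+=g+\pi,\qquad a_-=2u-g+N\pi.
\]
In both graphs there is an edge from any vertex to any vertex. The boundary maps $\partial_+$ and $\partial_-$ agree on $w$ and on the $v_i$, and
\begin{equation}\label{flip}
\partial w=-\pi,\qquad \partial_+u=u-g-\pi,\qquad \partial_-u=-\partial_+u+(N+1)\partial w.
\end{equation}
So they have the same image, and $\det\partial_-=-\det\partial_+$. Their common cokernel is $\Gamma$, and the class of $u$ in it is $\gamma$.

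\begin{prop}\label{prop:flip}
There is an isomorphism $uL(G_+)u*\cT\cong uL(G_-)u*\cT$.
\end{prop}
\begin{proof}
Consider presentations with generators $u,v_1,\dots,v_n,w,Z$, with the relations $v\cong\br(v)$ given by \eqref{common}, and with one of the following four pairs of further relations:
\[
\begin{array}{lll}
(1)\quad& u\cong a_+,\qquad& u\cong u+Z;\\
(2)& u\cong a_+,& u\cong a_-+Z;\\
(3)& u\cong u+Z,& u\cong a_-+Z;\\
(4)& u\cong u+Z,& u\cong a_-.
\end{array}
\]
By Lemma \ref{lem:coprod}, the endomorphism algebras of $u$ for (1) and (4) are the two algebras in the statement. We show that each presentation is obtained from the preceding one by Lemma \ref{lem:tietze}.

By \eqref{flip}, $u-a_-=\partial_-u$ is in the image of $\partial_+$. In $G_+$ every nonzero $x$ has $H(x)=G_+^0$. So $u\cong a_-$ in $\cP(G_+)$, by Proposition \ref{prop:exist}. This allows us to change the second relation of (1), and gives (2).

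The relations of (2) other than $u\cong a_+$ present $\cP(\tilde G)$, where $\tilde G$ is $G_-$ together with a sink $Z$ and one edge from $u$ to $Z$. In $\tilde G$ we have $H(a_+)=H(u+Z)=\tilde G^0$, and
\[
a_+-(u+Z)=(u-a_--Z)+(N+1)\pi=\partial u-(N+1)\partial w.
\]
So $a_+\cong u+Z$ in $\cP(\tilde G)$, again by Proposition \ref{prop:exist}. This gives (3).

Finally $a_-$ contains $u$, so the relation $u\cong u+Z$ yields $a_-+Z\cong a_-$. This gives (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:kp}]
By Bergman's coproduct theorem \cite[\S2]{berg1}, if $A$ and $B$ are nonzero unital algebras over a field, then $K_0(A*B)$ is the pushout of $K_0(A)\leftarrow\Z\to K_0(B)$. The group $K_0(\cT)$ is infinite cyclic and generated by $[1]$. Hence $A\to A*\cT$ induces an isomorphism of pointed $K_0$-groups. This proves the implication from left to right.

Conversely suppose that both pointed groups are isomorphic to $(\Gamma,\gamma)$. By \cite[\S2]{alps}, two purely infinite simple Leavitt path algebras of finite graphs are isomorphic if they have isomorphic pointed $K_0$-groups and the same value of $\det(I-A^t)$. If $\Gamma$ is infinite, both determinants are zero, and so $L(E)\cong L(F)$.

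If $\Gamma$ is finite, each determinant is $\pm\#\Gamma$. Let $\hat G_\pm$ be obtained from $G_\pm$ by adding one new vertex and one edge from it to $u$. Then
\[
L(\hat G_\pm)\cong L(G_\pm)_{u+\pi}\cong uL(G_\pm)u,
\]
where the second isomorphism holds by Proposition \ref{prop:exist}. These two algebras are purely infinite simple, with pointed $K_0$-group $(\Gamma,\gamma)$. The determinants of the graphs $\hat G_\pm$ are those of $\partial_\pm$, so they take both of the values $\pm\#\Gamma$. Hence each of $L(E)$ and $L(F)$ is isomorphic to $uL(G_+)u$ or to $uL(G_-)u$. Proposition \ref{prop:flip} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{aalp} G. Abrams, P. N. \'Anh, A. Louly and E. Pardo, \emph{The classification question for Leavitt path algebras}, J. Algebra \textbf{320} (2008), 1983--2026.

\bibitem{book} G. Abrams, P. Ara and M. Siles Molina, \emph{Leavitt path algebras}, Lecture Notes in Mathematics 2191, Springer, 2017.

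\bibitem{aap} G. Abrams and G. Aranda Pino, \emph{The Leavitt path algebras of arbitrary graphs}, Houston J. Math. \textbf{34} (2008), 423--442.

\bibitem{alps} G. Abrams, A. Louly, E. Pardo and C. Smith, \emph{Flow invariants in the classification of Leavitt path algebras}, J. Algebra \textbf{333} (2011), 202--231.

\bibitem{at} G. Abrams and M. Tomforde, \emph{Isomorphism and Morita equivalence of graph algebras}, Trans. Amer. Math. Soc. \textbf{363} (2011), 3733--3767.

\bibitem{abc} P. Ara, M. Brustenga and G. Corti\~nas, \emph{$K$-theory of Leavitt path algebras}, M\"unster J. Math. \textbf{2} (2009), 5--33.

\bibitem{ahl} P. Ara, R. Hazrat and H. Li, \emph{Graded $K$-theory, filtered $K$-theory and the classification of graph algebras}, Ann. K-Theory \textbf{7} (2022), 731--795.

\bibitem{amp} P. Ara, M. A. Moreno and E. Pardo, \emph{Nonstable $K$-theory for graph algebras}, Algebr. Represent. Theory \textbf{10} (2007), 157--178.

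\bibitem{arnone} G. Arnone, \emph{Graded homotopy classification of Leavitt path algebras}, preprint, 2023.

\bibitem{bhrs} T. Bates, J. H. Hong, I. Raeburn and W. Szyma\'nski, \emph{The ideal structure of the $C^*$-algebras of infinite graphs}, Illinois J. Math. \textbf{46} (2002), 1159--1176.

\bibitem{bm} R. Bentmann and R. Meyer, \emph{A more general method to classify up to equivariant $KK$-equivalence}, Doc. Math. \textbf{22} (2017), 423--454.

\bibitem{berg1} G. M. Bergman, \emph{Modules over coproducts of rings}, Trans. Amer. Math. Soc. \textbf{200} (1974), 1--32.

\bibitem{berg2} G. M. Bergman, \emph{Coproducts and some universal ring constructions}, Trans. Amer. Math. Soc. \textbf{200} (1974), 33--88.

\bibitem{bd} B. Bilich and A. Dor-On, \emph{Graded classification of Leavitt path algebras in terms of strong shift equivalence}, arXiv:2609.11834.

\bibitem{bls} A. Bj\"orner, L. Lov\'asz and P. W. Shor, \emph{Chip-firing games on graphs}, European J. Combin. \textbf{12} (1991), 283--291.

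\bibitem{bh} M. Boyle and D. Huang, \emph{Poset block equivalence of integral matrices}, Trans. Amer. Math. Soc. \textbf{355} (2003), 3861--3886.

\bibitem{lift} G. Corti\~nas, \emph{Lifting graph $C^*$-algebra maps to Leavitt path algebra maps}, Bull. Lond. Math. Soc. \textbf{54} (2022), 2188--2201.

\bibitem{ch} G. Corti\~nas and R. Hazrat, \emph{Classification conjectures for Leavitt path algebras}, arXiv:2401.04262.

\bibitem{cm1} G. Corti\~nas and D. Montero, \emph{Algebraic bivariant $K$-theory and Leavitt path algebras}, arXiv:1806.09204.

\bibitem{cm2} G. Corti\~nas and D. Montero, \emph{Homotopy classification of Leavitt path algebras}, arXiv:1806.09242.

\bibitem{dtk} D. Drinen and M. Tomforde, \emph{Computing $K$-theory and $\mathrm{Ext}$ for graph $C^*$-algebras}, Illinois J. Math. \textbf{46} (2002), 81--91.

\bibitem{dt} D. Drinen and M. Tomforde, \emph{The $C^*$-algebras of arbitrary graphs}, Rocky Mountain J. Math. \textbf{35} (2005), 105--135.

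\bibitem{errs} S. Eilers, G. Restorff, E. Ruiz and A. P. W. S\o rensen, \emph{The complete classification of unital graph $C^*$-algebras: geometric and strong}, Duke Math. J. \textbf{170} (2021), 2421--2517.

\bibitem{katsura} T. Katsura, \emph{On $C^*$-algebras associated with $C^*$-correspondences}, J. Funct. Anal. \textbf{217} (2004), 366--401.

\bibitem{matui} H. Matui, \emph{Topological full groups of one-sided shifts of finite type}, J. Reine Angew. Math. \textbf{705} (2015), 35--84.

\bibitem{no} P. Nyland and E. Ortega, \emph{Matui's AH conjecture for graph groupoids}, Doc. Math. \textbf{26} (2021), 1679--1727.

\bibitem{phillips} N. C. Phillips, \emph{A classification theorem for nuclear purely infinite simple $C^*$-algebras}, Doc. Math. \textbf{5} (2000), 49--114.

\bibitem{ror} M. R\o rdam, \emph{Classification of Cuntz--Krieger algebras}, $K$-Theory \textbf{9} (1995), 31--58.

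\bibitem{rt} E. Ruiz and M. Tomforde, \emph{Classification of unital simple Leavitt path algebras of infinite graphs}, J. Algebra \textbf{384} (2013), 45--83.

\end{thebibliography}
\end{document}
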